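\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\N{\mathrm N}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cL{\mathcal L}\def\cO{\mathcal O}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fe{\mathfrak e}
\def\ff{\mathfrak f}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\ba{\mathbf a}\def\bu{\mathbf u}\def\br{\mathbf r}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gr\"ossencharakters associated to CM abelian surfaces]{Non-vanishing and one-level densities in families of Gr\"ossencharakters associated to CM abelian surfaces}
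\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a self-dual Gr\"ossencharakter of weight one of a non-biquadratic quartic CM field, such as the one attached to the Jacobian of $y^2=x^5+d$, and let $\xi_k$ be the primitive character inducing $\xi^k$. The functions $L(s,\xi_k)$ have degree four and analytic conductor of size $k^4$. We evaluate their first moment over $k$, at and near the central point, with a power-saving error term. It follows unconditionally that every arithmetic progression contains infinitely many $k$ for which the central order of vanishing is the smallest one allowed by the root number. This covers central derivatives and non-critical central values. We also compute the one-level density for Fourier support in $(-\frac12,\frac12)$. Both results rest on a theorem asserting that the values of $\xi$ at primitive ideals of norm at most $X$ equidistribute in every arc of length $X^{-1/2-\delta}$. This goes below the scale reached by the usual application of the Riemann Hypothesis, and the analogous statement for CM elliptic curves is false. The proof uses the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang.
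\end{abstract}

\maketitle

\section{Introduction}

Let $d$ be a non-zero integer, and let $A_d$ be the Jacobian of the genus two curve $y^2=x^5+d$. This abelian surface has complex multiplication (CM) by $\Z[\zeta_5]$, and by Weil \cite{Weil} its $L$-function equals $L(s-\frac12,\xi)$ for a Gr\"ossencharakter $\xi$ of $\Q(\zeta_5)$.

We work in the following more general setting. Let $M$ be a quartic CM field which is not biquadratic, and let $F$ be its real quadratic subfield. Fix two embeddings $\alpha\mapsto\alpha_1$ and $\alpha\mapsto\alpha_2$ of $M$ into $\C$ which differ on $F$. Let $\xi$ be a unitary Gr\"ossencharakter of $M$, of conductor $\ff$, such that
\begin{equation}\label{def-xi}
\xi((\alpha))=\xi_{\mathrm{fin}}(\alpha)\,\frac{\alpha_1\alpha_2}{|\alpha_1\alpha_2|}
\qquad\text{and}\qquad \xi(\overline\fa)=\overline{\xi(\fa)}
\end{equation}
for $\alpha$ and $\fa$ coprime to $\ff$, where $\xi_{\mathrm{fin}}$ is a character of $(\cO_M/\ff)^\times$. Writing $\xi_k$ for the primitive character inducing $\xi^k$, we study the family
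\[
\cF:=\{L(s,\xi_k)\;:\;k\geq1\}.
\]
Its members are the $L$-functions of CM Hilbert newforms over $F$ of parallel weight $k+1$. Their root numbers $W(\xi_k)$ are $\pm1$. We say that $L(s,\xi_k)$ has \emph{minimal vanishing} if its order at $s=\frac12$ is $0$ when $W(\xi_k)=1$, and is $1$ when $W(\xi_k)=-1$. The Katz--Sarnak philosophy \cite{KS,SST} predicts that this happens for almost all $k$.

The corresponding family for a CM elliptic curve has been studied for a long time. Greenberg \cite{Gr} proved non-vanishing of the central values for all but finitely many odd $k$ with root number $1$, by combining an average over $k$ with $p$-adic interpolation. Rohrlich \cite{Ro} treated anticyclotomic twists of finite order. Low-lying zeros were studied by Waxman \cite{Wa} and Holm \cite{Holm}, and by David, Devin and Waxman \cite{DDW}. For the curves $y^2=x^3-dx$, the last paper splits the family into symplectic and orthogonal subfamilies, computes their one-level densities for Fourier support in $(-1,1)$, and deduces non-vanishing results under the Generalized Riemann Hypothesis (GRH). Moments for angular characters of imaginary quadratic fields have recently been computed by Gao \cite{Gao} and Ji \cite{Ji}.

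For CM fields of higher degree, theorems of Hida \cite{Hida} and Hsieh \cite{Hsieh} give generic non-vanishing of critical values in the full anticyclotomic family. Here that family has two parameters, and a generic statement gives no information on the line $\cF$. Moreover, $p$-adic interpolation sees neither the complex derivatives $L'(\frac12,\xi_k)$ nor the values $L(\frac12,\xi_k)$ for even $k$, which are not critical. As far as we know, in neither of these two cases was it known that infinitely many are non-zero.

We need some notation to state our results. Let $m$ be any fixed positive multiple of twice the order of $\xi_{\mathrm{fin}}$. The conductor $\ff_k$ of $\xi_k$ and the root number $W(\xi_k)$ depend only on $k$ modulo $m$, and $W(\xi_k)=1$ for even $k$ (Lemma~\ref{lem-sign}). For $1\le a\le m$ we therefore put
\[
\cF^a:=\{L(s,\xi_k)\;:\;k\ge1,\ k\equiv a \bmod m\},\qquad
Z_a(s):=\sum_{\fa=\overline\fa}\frac{\xi_a(\fa)}{\N(\fa)^s}.
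\]
Up to finitely many Euler factors, $Z_a(s)$ is $\zeta_F(2s)$ for even $a$ and $L(2s,\omega)$ for odd $a$, where $\omega$ is the quadratic character of $M/F$. With $D_M$ the discriminant of $M$, we set
\[
q_k:=|D_M|\,\N(\ff_k),\qquad
\gamma_k(s):=q_k^{s/2}(2\pi)^{-2s}\,\Gamma\big(s+\tfrac k2\big)^2,\qquad
X_k(s):=\frac{\gamma_k(1-s)}{\gamma_k(s)},
\]
so that $L(s,\xi_k)=W(\xi_k)X_k(s)L(1-s,\xi_k)$. Throughout, all constants may depend on $\xi$ and $m$. The main result of the paper is the following.

\begin{thm}\label{thm-main}
There is a $\delta>0$ such that, for $1\le a\le m$, all large $K$, all smooth $w$ supported in $[1,2]$, and $|s-\frac12|\le1/\log K$, one has
\[
\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)L(s,\xi_k)
=\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)\Big(Z_a(s)+W(\xi_a)X_k(s)Z_a(1-s)\Big)
+O\big(\|w\|_{C^2}K^{1-\delta}\big).
\]
For even $a$ the singularity of the main term at $s=\frac12$ is removable.
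\end{thm}

\begin{cor}\label{cor-main}
There is a $\delta'>0$ such that, for $1\le a\le m$ and all large $K$, the interval $[K,K+K^{1-\delta'}]$ contains an integer $k\equiv a \bmod m$ for which $L(s,\xi_k)$ has minimal vanishing.
\end{cor}

\begin{rem}
For an elliptic curve, the analytic conductor is the square of the size of the family. Here it is the fourth power. The approximate functional equation then has length $K^2$, and the off-diagonal terms, taken in absolute value, are as large as the diagonal term $1$. Even the Lindel\"of Hypothesis only bounds them by $K^\varepsilon$. The same ratio between conductor and family size occurs in the second moments of twisted modular $L$-functions treated in \cite{KMS,Li}.
\end{rem}

We also determine the symmetry type of each $\cF^a$. Let $\phi$ be an even Schwartz function whose Fourier transform $\widehat\phi(u)=\int\phi(t)e^{-2\pi itu}\dd t$ has compact support. Summing over the non-trivial zeros, which are not assumed to lie on the critical line, define
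\[
\cD(\phi,\xi_k):=\sum_{L(\frac12+i\gamma,\xi_k)=0}\phi\Big(\frac{\gamma\log(q_kk^4)}{2\pi}\Big),\qquad
\cD(K;\phi,\cF^a):=\frac mK\sum_{\substack{1\le k\le K\\ k\equiv a \bmod m}}\cD(\phi,\xi_k).
\]

\begin{thm}\label{thm-old}
If $\mathrm{supp}(\widehat\phi)\subset(-\frac12,\frac12)$, then
\[
\cD(K;\phi,\cF^a)=\widehat\phi(0)-\frac{(-1)^a}{2}\int_\R\widehat\phi(u)\dd u+O_\phi\Big(\frac1{\log K}\Big).
\]
\end{thm}

Thus $\cF^a$ is symplectic for even $a$ and orthogonal for odd $a$. The support corresponds to prime ideals of norm up to $K^2$, exactly as the support $(-1,1)$ does in \cite{DDW}.

\begin{cor}\label{cor-grh}
Assume GRH for the functions in $\cF$. If $a$ is even, or if $W(\xi_a)=-1$, then the members of $\cF^a$ with minimal vanishing have lower density at least $25\%$.
\end{cor}

Both theorems are deduced from a statement about the angles of ideals. Let $\cB$ be the set of integral ideals $\fb$ of $M$ which are coprime to $\ff\,\overline\fb$. Write $e(x)=e^{2\pi ix}$ and $\xi(\fb)=e(\vartheta(\fb))$, with $\vartheta(\fb)\in\R/\Z$.

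\begin{thm}\label{thm-arcs}
There are constants $c>0$ and $\kappa>0$ such that, for all $X\ge1$ and all arcs $I\subset\R/\Z$,
\[
\#\{\fb\in\cB\;:\;\N(\fb)\le X,\ \vartheta(\fb)\in I\}=c\,|I|X+O\big(|I|X^{1-\kappa}+X^{\frac12-\kappa}\big).
\]
\end{thm}

This is an asymptotic formula as soon as $|I|\ge X^{-1/2-\kappa/2}$. The usual argument with GRH gives an error $O(X^{1/2+\varepsilon})$, and so stops at $|I|=X^{-1/2+\varepsilon}$. For elliptic curves the scale $X^{-1/2}$ cannot be passed at all, because a non-real Gaussian integer $z$ has $|\arg z|\ge|z|^{-1}$. That repulsion is what drives the estimates of \cite{DDW}, and Theorem~\ref{thm-arcs} is our substitute for it.

The link with dynamics is that $\im(e^{-i\theta}\alpha_1\alpha_2)$ is an irrational quadratic form of signature $(2,2)$ in $\alpha$. Asking $\arg(\alpha_1\alpha_2)$ to lie within $X^{-1/2}$ of $\theta$ amounts to asking this form to take a bounded value. Such values were counted by Eskin, Margulis and Mozes \cite{EMM} using unipotent flows, and we follow their unfolding argument. The power saving comes from the theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}, who applied it to the spectra of flat tori in \cite{LMW2}. Two features of our problem are important. By working on a Hilbert modular quotient, with vectors that are primitive over $\cO_F$, we only meet test functions of compact support. And since $M$ is not biquadratic, the whole pencil of forms stays away from the rational ones, which gives uniformity in $\theta$.

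Two natural goals are not reached here. Unconditionally, we obtain $\gg K^{\delta'}$ values $k\le K$ with minimal vanishing, and not a positive proportion. Also, Theorem~\ref{thm-arcs} counts ideals and not prime ideals, so we do not evaluate sums over primes of norm beyond $K^2$. For elliptic curves that question is tied to primes of the form $n^2+1$; see \cite{GWX}.

The paper is organized as follows. Section~\ref{sec-background} collects the algebraic and Diophantine facts we need. In Section~\ref{sec-circles} we deduce from \cite{LMW} that certain expanding circles equidistribute. In Section~\ref{sec-arcs} we prove Theorem~\ref{thm-arcs} and derive a bound for sums of $\xi^k$ which is better than square-root cancellation on average. Theorem~\ref{thm-main} is proved in Section~\ref{sec-moment}, Theorem~\ref{thm-old} in Section~\ref{sec-old}, and the two corollaries in Section~\ref{sec-nv}.

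\section{Background}\label{sec-background}

We write $\|x\|$ for the distance from $x$ to the nearest integer. An ideal $\fa$ of $M$ is called \emph{invariant} if $\fa=\overline\fa$.

\subsection{Quartic CM Fields}
Since $M$ is not biquadratic, its only subfields are $\Q$, $F$ and $M$. The elements $x\in M$ with $x_1=x_2$ form a subfield which does not contain $F$, and so do those with $x_1=\overline{x_2}$. Hence
\begin{equation}\label{subfield}
x_1=x_2\ \text{ or }\ x_1=\overline{x_2}\quad\Longrightarrow\quad x\in\Q.
\end{equation}

Fix a norm $|\cdot|$ on the space of real quadratic forms on $M\otimes\R$, and consider the real plane
\[
P:=\{\alpha\mapsto\im(z\alpha_1\alpha_2)\;:\;z\in\C\}
\]
in this space.

\begin{lem}\label{lem-plane}
Let $\fc$ be a non-zero ideal of $\cO_M$. There is a $C>0$ such that $\dist(B,P)\gg_\fc|B|^{-C}$ for every non-zero quadratic form $B$ with $B(\fc)\subset\Z$.
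\end{lem}

\begin{proof}
We first show that $B\notin P$. The four embeddings $\sigma_1,\overline\sigma_1,\sigma_2,\overline\sigma_2$, where $\sigma_j(\alpha)=\alpha_j$, are independent linear forms. Their products in pairs are therefore independent quadratic forms. Suppose that $B=z\sigma_1\sigma_2+\overline z\,\overline\sigma_1\overline\sigma_2$ with $z\neq0$. As $B$ is rational on $M$, every automorphism of $\C$ must send $\{\sigma_1,\sigma_2\}$ to itself or to its complement. The Galois group of the normal closure of $\sigma_1(M)$ permutes the embeddings transitively, so the stabilizer of this pair has index two. It contains the stabilizer of $\sigma_1$, as well as an element taking $\sigma_1$ to $\sigma_2$. Its fixed field thus gives a quadratic subfield of $M$ on which $\sigma_1=\sigma_2$, contrary to \eqref{subfield}.

In the coordinates given by a $\Z$-basis of $\fc$, the form $B$ has integer coefficients, and $P$ is cut out by finitely many linear equations with algebraic integer coefficients. One of these linear forms is non-zero at $B$. Its value is an algebraic integer of bounded degree whose conjugates are $O(|B|)$, and so has absolute value $\gg|B|^{-C}$.
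\end{proof}

\subsection{Computing Conductors and Root Numbers}
We also regard $\xi$ as an idele class character. By \eqref{def-xi} it is trivial on norms from $M$ to $F$, and it is odd on $F_v^\times$ at each real place $v$. Its restriction to the ideles of $F$ is therefore $\omega$. In particular, every prime ramified in $M/F$ divides $\ff$, and
\begin{equation}\label{restriction}
\xi(\fp\cO_M)=\omega(\fp)\qquad\text{for primes $\fp$ of $F$ coprime to $\ff$.}
\end{equation}
For each $k$, the conductor $\ff_k$ is invariant and $\xi_k(\overline\fa)=\overline{\xi_k(\fa)}$. Hence $\xi_k$ takes values in $\{0,\pm1\}$ on invariant ideals.

\begin{lem}\label{lem-sign}
For $k\ge1$, the conductor $\ff_k$, the root number $W(\xi_k)$, and the values of $\xi_k$ on invariant ideals depend only on $k$ modulo $m$. If $k$ is even, then $W(\xi_k)=1$.
\end{lem}

\begin{proof}
The character $\xi_{m/2}$ has conductor $(1)$, so its square $\xi_m$ has conductor $(1)$ and equals $1$ on invariant ideals. This proves the claims on conductors and values. Twisting $\xi_k$ by $\xi_m$ multiplies the product of the finite local root numbers by the value of $\xi_m^{\pm1}$ at $\ff_k\mathfrak D$, where $\mathfrak D$ is the different of $M$. This ideal is invariant, so the value is $1$. The product of the two infinite root numbers is multiplied by $(-1)^m=1$.

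For even $k$, the character $\xi_k$ is trivial on the ideles of $F$. By the theorem of Fr\"ohlich and Queyrut \cite{FQ}, a character of a quadratic extension with this property has root number $1$.
\end{proof}

The invariant ideals are freely generated by the primes of $M$ ramified over $F$ and the ideals $\fp\cO_M$ with $\fp$ unramified. By \eqref{restriction},
\begin{equation}\label{Z-factor}
Z_a(s)=L(2s,\omega^a)E_a(s),
\end{equation}
where $L(s,\omega^a)=\zeta_F(s)$ for even $a$. Here $E_a$ is a finite product of factors $(1\pm n^{-s})^{\pm1}$ with integers $n\ge2$. Thus $Z_a(\frac12)>0$ when $a$ is odd. When $a$ is even, $Z_a$ has a simple pole at $\frac12$ with residue $r_a>0$. There are no other poles in $\re(s)>0$.

\subsection{Angles of Ideals}
For each prime $\fp$ of $M$ dividing $\ff$, choose a uniformizer at $\fp$ and let $e(\vartheta(\fp))$ be the value of the idele class character $\xi$ there. This extends $\vartheta$ to a homomorphism from all fractional ideals to $\R/\Z$, and
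\begin{equation}\label{angle}
\xi_k(\fa)=e(k\vartheta(\fa))\qquad\text{whenever }(\fa,\ff_k)=1.
\end{equation}
As in \cite{Gr,Ro}, ideals of very small norm are handled by Diophantine approximation. Liouville's inequality is enough for us.

\begin{lem}\label{lem-liouville}
There is a $c_0\in(0,\frac14]$ such that $\|m\vartheta(\fa)\|\gg K^{-1/4}$ for all $K\ge1$ and all non-invariant integral ideals $\fa$ with $\N(\fa)\le2K^{c_0}$.
\end{lem}

\begin{proof}
Let $h$ be the class number of $M$. After multiplying by a unit, we may write $\fa^h=(\alpha)$ with $|\alpha_1|\asymp|\alpha_2|\asymp\N(\fa)^{h/4}$. Then $e(hm\vartheta(\fa))=\beta/\overline\beta$, where $\beta=(\alpha_1\alpha_2)^{m/2}$.

If $\beta=\overline\beta$, then $x=(\alpha/\overline\alpha)^{m/2}$ satisfies $x_1=\overline{x_2}$. By \eqref{subfield} this forces $x=\pm1$, so that $\fa$ is invariant. Therefore $\beta-\overline\beta$ is a non-zero algebraic integer. It has degree at most $8$, and its conjugates are $O(\N(\fa)^{hm/4})$. It follows that $\|m\vartheta(\fa)\|\gg|\beta/\overline\beta-1|\gg\N(\fa)^{-2hm}$, and we take $c_0=1/(8hm)$.
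\end{proof}

\section{Computing Averages over Expanding Circles}\label{sec-circles}

In this section we fix an integral ideal $\fc$ coprime to $\ff$, on which constants may depend. Identify $\C$ with $\R^2$, and identify $M\otimes\R$ with $\R^2\times\R^2$ by means of
\[
\alpha\longmapsto(\overline{\alpha_1},\alpha_2).
\]
Then $G:=\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\R)$ is the group of $F\otimes\R$-linear automorphisms of $M\otimes\R$ of determinant one. Put $n_0:=3\N(\ff)$ and
\[
\Gamma:=\{\gamma\in G\;:\;\gamma\fc=\fc,\ \gamma\text{ acts trivially on }\fc/n_0\fc\}.
\]
This is an arithmetic lattice in $G$, commensurable with a conjugate of $\mathrm{SL}_2(\cO_F)$. It is torsion-free because $n_0\ge3$. We give $G/\Gamma$ its invariant probability measure $\mu$, and the distance induced by a right-invariant Riemannian metric on $G$.

Let $H\subset G$ be the diagonal copy of $\mathrm{SL}_2(\R)$, with elements
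\[
\ba_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\qquad
\bu_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
\br_\psi=\begin{pmatrix}\cos\psi&\sin\psi\\-\sin\psi&\cos\psi\end{pmatrix}.
\]
The matrix $\br_\psi$ acts on $\C$ as multiplication by $e^{-i\psi}$. The $H$-invariant quadratic forms are the multiples of $Q(z_1,z_2):=\det(z_1,z_2)=\im(\overline{z_1}z_2)$. For $\theta\in\R$ let $g_\theta:=(1,\br_\theta)\in G$. Then $Q(g_\theta\alpha)=\im(e^{-i\theta}\alpha_1\alpha_2)$, so that
\begin{equation}\label{in-P}
Q\circ(hg_\theta)\in P\qquad\text{for all }h\in H,\ \theta\in\R.
\end{equation}

An $H$-orbit in $G/\Gamma$ is called periodic if its stabilizer is a lattice in $H$, and its volume is the covolume of that lattice. We quote the following theorem.

\begin{thm}[{Lindenstrauss--Mohammadi--Wang \cite[Thm.~1.1]{LMW}}]\label{thm-LMW}
Let $\Gamma$ be an arithmetic lattice in $G$. There are constants $A,\kappa_1>0$ and a Sobolev norm $\mathcal S$, depending only on $G/\Gamma$, with the following property. Let $x_0\in G/\Gamma$, let $R$ be large enough in terms of $G/\Gamma$ and the injectivity radius at $x_0$, and let $T\ge R^A$. Then at least one of the following holds.
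\begin{enumerate}
\item For every $f\in C_c^\infty(G/\Gamma)$,
\[
\Big|\int_0^1f(\ba_T\bu_rx_0)\dd r-\int f\dd\mu\Big|\le\mathcal S(f)R^{-\kappa_1}.
\]
\item There is an $x\in G/\Gamma$ such that $Hx$ is periodic of volume at most $R$, and
\[
\dist(x,x_0)\le R^A(\log T)^AT^{-1}.
\]
\end{enumerate}
\end{thm}

We only use functions $f$ supported in a fixed compact set. For these, $\mathcal S(f)\ll\|f\|_{C^N}$, where $N\ge1$ is an integer which is fixed from now on.

To exclude the second alternative we must know that periodic orbits of small volume come from integral forms of small height. Comparisons of this kind are well known (see \cite{EMV}). We include a direct proof of the case we need.

\begin{lem}\label{lem-periodic}
Let $g$ lie in a fixed compact subset of $G$, and suppose that $Hg\Gamma$ is periodic of volume at most $R$, where $R\ge2$. Then $Q\circ g$ is proportional to a non-zero form $B$ with $B(\fc)\subset\Z$ and $|B|\ll R^{18}$.
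\end{lem}

\begin{proof}
View $\Lambda:=H\cap g\Gamma g^{-1}$ as a torsion-free Fuchsian group acting on the hyperbolic plane $\mathbb H$. Its covolume is $O(R)$. Since $\Gamma$ acts freely and properly discontinuously on $\mathbb H\times\mathbb H$ and $g$ is bounded, we have $\dist(i,hi)\gg1$ for all $h\in\Lambda\setminus\{1\}$.

For $r\ge2$, let $\Lambda_r$ be the group generated by those $h\in\Lambda$ with $\dist(i,hi)\le2r$. Two points of the disc of radius $r$ about $i$ which are equivalent under $\Lambda$ are already equivalent under $\Lambda_r$. So the image of this disc in $\Lambda_r\backslash\mathbb H$ has area $O(R)$.

We claim that this area is $\gg e^r$ if $\Lambda_r$ is cyclic. This is clear if $\Lambda_r$ is trivial. Otherwise a generator is parabolic or hyperbolic. There are then coordinates $(t,y)$ on $\mathbb H$ in which it acts by $t\mapsto t+1$ and the metric is $\mathrm dy^2+\ell(y)^2\mathrm dt^2$, where $\ell(y)$ is a multiple of $e^y$ or of $\cosh y$. We may assume that $i=(0,y_0)$ with $y_0\ge0$. Then $\ell(y_0)\gg1$, and $\ell(y_0+v)\ge\frac12e^v\ell(y_0)$ for $v\ge0$. The region
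\[
|t|<\min\big(\tfrac12,\ell(y_0)^{-1}\big),\qquad 0\le y-y_0\le r-1
\]
lies in the disc, injects into the quotient, and has area $\gg e^r$. This proves the claim.

Take $e^r$ to be a large constant multiple of $R$. Then $\Lambda_r$ is a torsion-free Fuchsian group which is not cyclic, so it is Zariski dense in $H$. The elements $h$ which generate it have entries $O(R)$. The corresponding $\gamma=g^{-1}hg\in\Gamma$ are thus given, in a basis of $\fc$, by integer matrices with entries $O(R)$. The equations $B\circ\gamma=B$ form a linear system in the ten coefficients of $B$, with integer coefficients of size $O(R^2)$. By Zariski density, its solutions are exactly the multiples of $Q\circ g$. The system has rank nine, and Cramer's rule gives a non-zero integral solution of size $O(R^{18})$.
\end{proof}

\begin{prop}\label{prop-circle}
There is a $\kappa_2\in(0,\frac12)$ such that, for all $\theta\in\R$, all $T\ge1$, and all smooth $f$ supported in a fixed compact subset of $G/\Gamma$,
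\[
\int_0^{2\pi}f(\ba_T\br_\psi g_\theta\Gamma)\dd\psi=2\pi\int f\dd\mu+O\big(T^{-\kappa_2}\|f\|_{C^N}\big).
\]
\end{prop}

\begin{proof}
We may assume that $T$ is large and $\|f\|_{C^N}=1$. Let $x_0=hg_\theta\Gamma$, with $h$ in a fixed compact subset of $H$. These points lie in a compact set, so their injectivity radii are bounded below. We apply Theorem~\ref{thm-LMW} with $R=T^{c_1}$, for a small $c_1>0$.

Suppose that the second alternative holds, and put $\varepsilon=R^A(\log T)^AT^{-1}$. Then $x=g\Gamma$ with $g$ within distance $\varepsilon$ of $hg_\theta$. By \eqref{in-P}, $\dist(Q\circ g,P)\ll\varepsilon$. On the other hand $|Q\circ g|\asymp1$, so Lemmas~\ref{lem-periodic} and~\ref{lem-plane} give $\dist(Q\circ g,P)\gg R^{-18(C+1)}$. These bounds are incompatible if $c_1$ is small enough. Hence, for some $\kappa_2\in(0,\frac12)$,
\begin{equation}\label{horocycle}
\int_0^1f(\ba_T\bu_rhg_\theta\Gamma)\dd r=\int f\dd\mu+O(T^{-2\kappa_2}).
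\end{equation}

Let $x=\br_{\psi_0}g_\theta\Gamma$ and $0<\epsilon\le1$. For $1\le L\le2$ we have
\[
\int_{-1}^{L-1}f(\ba_T\bu_rx)\dd r=L\int_0^1f(\ba_{TL}\bu_r\,\ba_L^{-1}\bu_{-1}x)\dd r.
\]
Applying \eqref{horocycle} with $L=1+\epsilon$ and with $L=1$, and subtracting, we get
\[
\int_0^\epsilon f(\ba_T\bu_rx)\dd r=\epsilon\int f\dd\mu+O(T^{-2\kappa_2}).
\]
For $0\le\psi\le\epsilon$ we can write $\br_\psi=b_\psi\bu_{\tan\psi}$, with $b_\psi=1+O(\epsilon)$ lower triangular. Then also $\ba_Tb_\psi\ba_T^{-1}=1+O(\epsilon)$, and therefore
\[
\int_0^\epsilon f(\ba_T\br_\psi x)\dd\psi=\epsilon\int f\dd\mu+O(\epsilon^2+T^{-2\kappa_2}).
\]
The proposition follows on cutting the circle into equal arcs of length $\epsilon\asymp T^{-\kappa_2}$.
\end{proof}

We next construct the functions to which this will be applied. Call $\alpha\in\fc$ \emph{primitive} if $\alpha\notin\fp\fc$ for every prime $\fp$ of $F$. Let $\cA$ be the set of primitive elements in one residue class of $\fc$ modulo $n_0\fc$, and suppose that it is non-empty. It is stable under $\Gamma$. For a compactly supported function $\Phi$ on $(\R^2\setminus\{0\})^2$, put
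\[
f_\Phi(g\Gamma):=\sum_{\alpha\in\cA}\Phi(g\alpha).
\]

\begin{lem}\label{lem-siegel}
Let $\Phi$ be smooth and supported in a fixed compact subset of $(\R^2\setminus\{0\})^2$. Then $f_\Phi$ is supported in a fixed compact subset of $G/\Gamma$, and $\|f_\Phi\|_{C^N}\ll\|\Phi\|_{C^N}$. Moreover $\int f_\Phi\dd\mu=c_\cA\int_{\R^4}\Phi$, where $c_\cA>0$ does not depend on $\Phi$.
\end{lem}

\begin{proof}
For $z=(z_1,z_2)\in\R^2\times\R^2$ write $\Pi(z)=|z_1||z_2|$. Suppose that $\Phi(g\alpha)\ne0$ for some $\alpha\in\cA$, so that $\Pi(g\alpha)\asymp1$. Let $\beta\in\fc$ be non-zero. If $\beta=n\alpha$ with $n\in F$, then $n\in\cO_F$ because $\alpha$ is primitive, and so $\Pi(g\beta)\ge\Pi(g\alpha)$. Otherwise $\overline\alpha\beta-\alpha\overline\beta$ is a non-zero integer of $M$. As $g$ preserves the determinant on each factor,
\[
\Pi(g\alpha)\Pi(g\beta)\ge\prod_{j=1}^2|\im(\overline{\alpha_j}\beta_j)|\ge\frac14.
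\]
In both cases $\Pi(g\beta)\gg1$, so the lattice $g\fc$ has no short non-zero vector. By Mahler's criterion for the arithmetic quotient $G/\Gamma$, the point $g\Gamma$ lies in a fixed compact set.

We may now take $g$ bounded. Then only $O(1)$ terms contribute to $f_\Phi$ near $g\Gamma$, which gives the bound for the derivatives. Finally, $\Phi\mapsto\int f_\Phi\dd\mu$ defines a non-zero $G$-invariant Radon measure on $(\R^2\setminus\{0\})^2$. This set is a single $G$-orbit, so the measure is a positive multiple of Lebesgue measure.
\end{proof}

\section{Counting Ideals in Short Arcs}\label{sec-arcs}

We begin with a smooth form of Theorem~\ref{thm-arcs}.

\begin{prop}\label{prop-smooth}
There are constants $c>0$ and $\kappa_0\in(0,\frac14)$ with the following property. Let $X\ge1$ and $\tau\in\R$, and let $U$ and $V$ be smooth functions supported in $[\frac12,2]$ and $[-1,1]$ respectively. Then
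\[
\sum_{\fb\in\cB}U\Big(\frac{\N(\fb)}X\Big)\sum_{n\in\Z}V\big(\sqrt X(\vartheta(\fb)-\tau+n)\big)
=c\sqrt X\int U\int V+O\big(X^{\frac12-\kappa_0}\|U\|_{C^N}\|V\|_{C^N}\big).
\]
\end{prop}

\begin{proof}
We may assume that $T:=\sqrt X$ is large and that $\|U\|_{C^N}=\|V\|_{C^N}=1$. Let $\fc$ run over integral representatives of the ideal classes, coprime to $\ff$, and write $\fb\fc=(\alpha)$. Since the primes ramified in $M/F$ divide $\ff$, we have $\fb\in\cB$ if and only if $\alpha\in\fc$ is primitive and coprime to $\ff$.

The unit group has rank one, so we can fix a non-negative $v\in C_c^\infty(\R)$ such that
$\sum_{\varepsilon\in\cO_M^\times}v(x+\log|\varepsilon_1/\varepsilon_2|)=1$ for all $x$. We may then sum over all generators $\alpha$, with the weight $v(\log|\alpha_1/\alpha_2|)$. For $y_1,y_2>0$ put
\[
\Omega(y_1,y_2):=U\Big(\frac{y_1^2y_2^2}{\N(\fc)}\Big)\,v\Big(\log\frac{y_1}{y_2}\Big),
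\]
and let $\Omega$ vanish elsewhere.

On a residue class modulo $n_0\fc$ the value $\xi_{\mathrm{fin}}(\alpha)$ is constant. By \eqref{def-xi}, $2\pi\vartheta(\fb)$ then differs from $\arg(\alpha_1\alpha_2)$ by a constant. Our sum is therefore a finite sum of expressions
\[
\Sigma:=\sum_{\alpha\in\cA}\Omega(r_1,r_2)\,V\Big(\frac{T\Delta(\alpha)}{2\pi}\Big).
\]
Here $\cA$ is as in Lemma~\ref{lem-siegel}, $r_j=|\alpha_j|/\sqrt T$, and $\Delta(\alpha)\in(-\pi,\pi]$ is congruent to $\arg(\alpha_1\alpha_2)-\theta$ for some $\theta=\theta(\tau,\fc,\cA)$.

Fix a smooth $\rho$ supported in $[-1,1]$ with $\int\rho=1$, and define
\[
\Phi\big((x_1,y_1),(x_2,y_2)\big):=\Omega(y_1,y_2)\,\rho\Big(\frac{x_1}{y_1}\Big)\,V\Big(\frac1{2\pi}\Big(\frac{x_1}{y_1}-\frac{x_2}{y_2}\Big)\Big).
\]
This function satisfies the hypothesis of Lemma~\ref{lem-siegel}, and $\|\Phi\|_{C^N}\ll1$. Changing variables, we find that
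\[
\int_{\R^4}\Phi=2\pi\int V\iint\Omega(y_1,y_2)y_1y_2\dd y_1\dd y_2=\frac{\pi\N(\fc)}2\int v\int U\int V.
\]

Write the two components of $\br_\psi g_\theta\alpha$ as $\sqrt T\,r_j(\sin t_j,\cos t_j)$, with $t_j\in(-\pi,\pi]$. Modulo $2\pi$, we have $t_1-t_2\equiv\Delta(\alpha)$, and $t_1-\psi$ is independent of $\psi$. The components of $\ba_T\br_\psi g_\theta\alpha$ are $(Tr_j\sin t_j,\,r_j\cos t_j)$, so that
\begin{align*}
\Phi(\ba_T\br_\psi g_\theta\alpha)
&=\Omega(r_1\cos t_1,r_2\cos t_2)\,\rho(T\tan t_1)\,V\Big(\frac{T(\tan t_1-\tan t_2)}{2\pi}\Big)\\
&=\Omega(r_1,r_2)\,\rho(Tt_1)\,V\Big(\frac{T\Delta(\alpha)}{2\pi}\Big)+O(T^{-2}).
\end{align*}
Indeed, both products vanish unless $r_1,r_2\asymp1$ and $t_1,t_2\ll1/T$, and the error term is only present in that range. We integrate over $\psi$ and sum over the $O(T^2)$ elements $\alpha\in\fc$ with $r_1,r_2\asymp1$. This gives
\[
\Sigma=T\int_0^{2\pi}f_\Phi(\ba_T\br_\psi g_\theta\Gamma)\dd\psi+O(1).
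\]
By Proposition~\ref{prop-circle} and Lemma~\ref{lem-siegel}, $\Sigma=2\pi c_\cA T\int\Phi+O(T^{1-\kappa_2})$. The main term does not depend on $\theta$, and the result follows on summing over the finitely many $\fc$ and $\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-arcs}]
Let $Y\ge1$, let $I'$ be an arc of length at most $Y^{-1/2}$, and let $0<\epsilon\le\frac1{10}$. We count the $\fb\in\cB$ with $\frac34Y<\N(\fb)\le\frac32Y$ and $\vartheta(\fb)\in I'$. After rescaling, each of the two indicator functions lies between non-negative smooth functions of $C^N$-norm $O(\epsilon^{-N})$ whose integrals differ by $O(\epsilon)$. By Proposition~\ref{prop-smooth}, the count is
\[
\tfrac34c\,|I'|Y+O\big(\epsilon Y^{\frac12}+\epsilon^{-2N}Y^{\frac12-\kappa_0}\big).
\]
With $\kappa=\kappa_0/(2N+1)$ and $\epsilon=\frac1{10}Y^{-\kappa}$, the error is $O(Y^{1/2-\kappa})$. Now cut $I$ into $O(1+|I|\sqrt Y)$ such arcs, and sum over $Y=\frac23\cdot2^{-j}X\ge1$ with $j\geq0$. Only $O(1)$ ideals are left over.
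\end{proof}

The Lindel\"of Hypothesis would bound the next sum by $K^{1+\varepsilon}X^{1/2}$. The additional saving is what makes the first moment accessible.

\begin{prop}\label{prop-cancel}
There is a $\delta_0\in(0,\frac12)$ with the following property. Let $K\ge2$, $1\le X\le K^{2+\delta_0}$ and $\tau\in\R$, and let $w$ and $U$ be smooth functions supported in $[1,2]$ and $[\frac12,2]$ respectively. Then
\[
\sum_kw\Big(\frac kK\Big)e(k\tau)\sum_{\fb\in\cB}\xi(\fb)^k\,U\Big(\frac{\N(\fb)}X\Big)\ll KX^{\frac12-\delta_0}\|w\|_{C^2}\|U\|_{C^N}.
\]
\end{prop}

\begin{proof}
Normalize both norms to be $1$, and put $D(x):=\sum_kw(k/K)e(kx)$. The sum in question is $S=\sum_{\fb}U(\N(\fb)/X)D(\vartheta(\fb)+\tau)$. Summing by parts twice gives
\begin{equation}\label{kernel}
D^{(j)}(x)\ll_jK^{j+1}(1+K\|x\|)^{-2}\qquad(j\ge0).
\end{equation}
Also $\int_0^1D=w(0)=0$. Let $\eta:=\kappa_0/(N+1)$.

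Suppose first that $X\le K^{2-\eta}$. We apply Theorem~\ref{thm-arcs} to arcs of length $1/K$, and use \eqref{kernel} with $j=0$. This yields
\[
S\ll K\big(X/K+X^{\frac12-\kappa}\big)\ll K\big(X^{\frac12-\frac\eta4}+X^{\frac12-\kappa}\big).
\]

Suppose next that $K^{2-\eta}\le X\le K^{2+\eta}$. Let $J=\lceil\sqrt X\rceil$, and fix a smooth $\rho_0$ supported in $[-1,1]$ with $\sum_{j\in\Z}\rho_0(x-j)=1$. Put
\[
V_j(y):=\rho_0\Big(\frac{Jy}{\sqrt X}\Big)D\Big(\tau+\frac jJ+\frac y{\sqrt X}\Big),
\quad\text{so that}\quad
D(x+\tau)=\sum_{j=1}^J\sum_{n\in\Z}V_j\Big(\sqrt X\Big(x-\frac jJ+n\Big)\Big).
\]
We apply Proposition~\ref{prop-smooth} to each $V_j$. The main terms cancel, because $\sum_j\int V_j=\sqrt X\int_0^1D=0$. By \eqref{kernel},
\[
\sum_{j=1}^J\|V_j\|_{C^N}\ll K\Big(1+\frac K{\sqrt X}\Big)^N\Big(1+\frac{\sqrt X}K\Big)\ll K^{1+\kappa_0/2}.
\]
Since $K\le X$, we obtain $S\ll KX^{1/2-\kappa_0/2}$. So we may take $\delta_0=\min(\eta/4,\kappa)$.
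\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-moment}

Assume that $\|w\|_{C^2}=1$, and write $s=\frac12+z$. For even $a$ we have $W(\xi_a)X_k(\frac12)=1$, so the poles of $Z_a(s)$ and $Z_a(1-s)$ cancel in the main term. Both sides of the formula are thus holomorphic for $|z|\le1/\log K$. By the maximum principle, we may assume that $|z|=1/\log K$.

The approximate functional equation \cite[Thm.~5.3]{IK} reads
\begin{equation}\label{afe}
L(s,\xi_k)=I_k(s)+W(\xi_a)X_k(s)I_k(1-s),
\end{equation}
where
\[
I_k(s):=\frac1{2\pi i}\int_{(2)}L(s+u,\xi_k)\frac{\gamma_k(s+u)}{\gamma_k(s)}e^{u^2}\frac{\mathrm du}u.
\]
As $q_k=q_a$ is fixed, we may treat $k$ as a continuous variable in $\gamma_k$. Let $K\le k\le2K$, and let $\re(u)$ lie in a fixed bounded interval. Then
\begin{equation}\label{stirling}
\frac{\partial^j}{\partial k^j}\,\frac{\gamma_k(s+u)}{\gamma_k(s)}\ll K^{2\re(u)-j}e^{O(|u|)}\qquad(0\le j\le2).
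\end{equation}
For $j=0$ this follows from Stirling's formula, even for complex $k$ within $K/2$ of $[K,2K]$. The other cases then follow from Cauchy's estimate. The choice $u=1-2s$ shows that multiplying $w(k/K)$ by $X_k(s)$ changes the $C^2$-norm of the weight by at most a bounded factor. The next lemma therefore applies to both terms of \eqref{afe}.

\begin{lem}\label{lem-offdiag}
Let $I_k^{\mathrm{inv}}(s)$ be the integral obtained from $I_k(s)$ by replacing $L(s+u,\xi_k)$ with $Z_a(s+u)$. There is a $\delta\in(0,\frac12)$ such that, for $|s-\frac12|=1/\log K$ and $\|w\|_{C^2}\ll1$,
\[
\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)\big(I_k(s)-I_k^{\mathrm{inv}}(s)\big)\ll K^{1-\delta}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem-sign}, $I_k-I_k^{\mathrm{inv}}$ is the contribution of the non-invariant ideals to $I_k$. Every integral ideal factors uniquely as $\fe\fn\fb$, where all prime factors of $\fe$ divide $\ff$, the ideal $\fn$ is invariant and coprime to $\ff$, and $\fb\in\cB$. The product is non-invariant exactly when $\fe\fb$ is.

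Fix a smooth $U\geq0$ supported in $[\frac12,2]$ such that $\sum_XU(x/X)=1$ for $x\ge1$, where $X$ runs over $1,2,4,\dots$. We insert this partition with $x=\N(\fb)$. The terms with $X>K^{2+\delta_0}$ contribute $O(1)$, as we see from \eqref{stirling} by moving the contour far to the right.

In the remaining terms we move the contour to $\re(u)=2/\log K$. Then $\sigma:=\re(s+u)\ge\frac12+1/\log K$. The sum over $\fn$ does not depend on $k$, and it is at most $\zeta_F(2\sigma)\ll\log K$. We absorb the quotient of gamma factors into $w$, using \eqref{stirling}, and the factor $(\N(\fb)/X)^{-s-u}$ into $U$. This multiplies their norms by $O(e^{O(|u|)})$, so the integral over $u$ costs a further factor $O(\log K)$. Keeping the names $w$ and $U$ for the new weights, it remains to bound
\[
\sum_{\fe}\sum_{X\le K^{2+\delta_0}}\frac{|S(\fe,X)|}{(X\N(\fe))^{1/2}},\quad\text{where}\quad
S(\fe,X):=\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)\sum_{\substack{\fb\in\cB\\ \fe\fb\neq\overline{\fe\fb}}}\xi_k(\fe\fb)\,U\Big(\frac{\N(\fb)}X\Big).
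\]
We may assume that $(\fe,\ff_a)=1$, so that $\xi_k(\fe\fb)=e(k\vartheta(\fe\fb))$ by \eqref{angle}. We detect the congruence on $k$ with additive characters modulo $m$.

If $X\N(\fe)\le K^{c_0}$, then Lemma~\ref{lem-liouville} and \eqref{kernel} show that the sum over $k$ is $O(1)$ for each pair $(\fe,\fb)$. These terms contribute $O(K^{c_0})$ in total.

If $X\N(\fe)>K^{c_0}$, we use Proposition~\ref{prop-cancel} with $\tau=\vartheta(\fe)+j/m$, for $1\le j\le m$. The condition $\fe\fb\neq\overline{\fe\fb}$ can only remove the term $\fb=(1)$, which occurs for $X=1$ and is $O(K)$. Hence $S(\fe,X)\ll KX^{1/2-\delta_0}$, and these terms contribute
\[
\ll K\sum_{X\N(\fe)>K^{c_0}}(X\N(\fe))^{-\delta_0}\ll K^{1-c_0\delta_0/2}.
\]
Here we used that $\sum_{X,\fe}(X\N(\fe))^{-\delta_0/2}$ converges, being a finite product of geometric series. The lemma follows with $\delta=c_0\delta_0/3$.
\end{proof}

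It remains to evaluate $I_k^{\mathrm{inv}}$. We move the contour to $\re(u)=-\frac14$. By \eqref{Z-factor} and \eqref{stirling}, the new integral is $O(K^{-1/2})$. The pole at $u=0$ has residue $Z_a(s)$. For even $a$ there is also a pole at $u=-z$, with residue
\[
-r_a\frac{\gamma_k(\frac12)}{\gamma_k(s)}\frac{e^{z^2}}z.
\]
In that case $W(\xi_a)=1$, and the corresponding residue in $W(\xi_a)X_k(s)I_k^{\mathrm{inv}}(1-s)$ is the same with the opposite sign. For every $a$ we thus have
\[
I_k^{\mathrm{inv}}(s)+W(\xi_a)X_k(s)I_k^{\mathrm{inv}}(1-s)=Z_a(s)+W(\xi_a)X_k(s)Z_a(1-s)+O(K^{-1/2}).
\]
Together with \eqref{afe} and Lemma~\ref{lem-offdiag}, this proves Theorem~\ref{thm-main}. \qed

\section{Computing $\cD(K;\phi,\cF^a)$}\label{sec-old}

We now prove Theorem~\ref{thm-old}. Let $\mathrm{supp}(\widehat\phi)\subset[-\nu,\nu]$ with $0<\nu<\frac12$, and put $\cL_k:=\log(q_kk^4)$, so that $\cL_k>1$. Constants in this section may depend on $\phi$. The explicit formula \cite[Thm.~5.12]{IK} and Stirling's formula give
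\begin{equation}\label{explicit}
\cD(\phi,\xi_k)=\widehat\phi(0)-\frac2{\cL_k}\sum_{\mathfrak P}\sum_{n\ge1}\frac{\xi_k(\mathfrak P)^n\log\N(\mathfrak P)}{\N(\mathfrak P)^{n/2}}\,\widehat\phi\Big(\frac{n\log\N(\mathfrak P)}{\cL_k}\Big)+O\Big(\frac1{\cL_k}\Big),
\end{equation}
where $\mathfrak P$ runs over the primes of $M$. The primes dividing $\ff$ contribute $O(1/\cL_k)$. So do the terms with $n\ge2$ and $\mathfrak P$ inert over $F$.

Let $\mathfrak P=\fp\cO_M$ be inert and coprime to $\ff$. Then $\xi_k(\mathfrak P)=(-1)^k$ by \eqref{restriction}, and $\N(\mathfrak P)=\N_F(\fp)^2$. The inert primes $\fp$ with $\N_F(\fp)\le x$ satisfy the Mertens estimate $\sum\log\N_F(\fp)/\N_F(\fp)=\frac12\log x+O(1)$. By partial summation, their terms with $n=1$ contribute
\[
-\frac{2(-1)^k}{\cL_k}\int_0^\infty\widehat\phi\Big(\frac{2t}{\cL_k}\Big)\dd t+O\Big(\frac1{\cL_k}\Big)
=-\frac{(-1)^k}2\int_\R\widehat\phi(u)\dd u+O\Big(\frac1{\cL_k}\Big).
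\]
The average of $1/\cL_k$ over $k\le K$ is $O(1/\log K)$. Theorem~\ref{thm-old} is therefore a consequence of the next lemma.

\begin{lem}
The split primes not dividing $\ff$ contribute $O\big((K^{2\nu-1}+K^{-c_0\kappa})(\log K)^2\big)$ to $\cD(K;\phi,\cF^a)$.
\end{lem}

\begin{proof}
The powers of these primes are non-invariant elements of $\cB$, and only those of norm $O(K^{4\nu})$ occur in \eqref{explicit}. The function $t\mapsto t\,\widehat\phi(yt)$ has bounded derivative, uniformly in $y$, and $1/\cL_k$ is monotonic on the progression. By partial summation in $k$, the contribution is
\[
\ll\log K\sum_{\substack{\fb\in\cB\\ 1<\N(\fb)\ll K^{4\nu}}}\frac1{\N(\fb)^{1/2}}\min\Big(1,\frac1{K\|m\vartheta(\fb)\|}\Big).
\]
By Lemma~\ref{lem-liouville}, the part of the sum with $\N(\fb)\le K^{c_0}$ is $O(K^{-1/2})$.

Now consider a range $X<\N(\fb)\le2X$ with $X\geq K^{c_0}$. By Theorem~\ref{thm-arcs}, it contains $O(2^jX/K+X^{1/2-\kappa})$ ideals of $\cB$ with $\|m\vartheta(\fb)\|\le2^j/K$. We sum this with weight $2^{-j}$ over $1\le2^j\le K$. The part of the sum coming from this range is then
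\[
\ll\frac{X^{1/2}\log K}K+X^{-\kappa}.
\]
Summing over dyadic $X$ completes the proof.
\end{proof}

\section{Non-vanishing results}\label{sec-nv}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Write $\mathcal M_k(s):=Z_a(s)+W(\xi_a)X_k(s)Z_a(1-s)$. We have $X_k(\frac12)=1$ and, by Stirling's formula, $X_k'(\frac12)=-4\log k+O(1)$. Expanding at $s=\frac12$, we find
\begin{align*}
\mathcal M_k(\tfrac12)&=4r_a\log k+O(1)&&\text{if $a$ is even,}\\
\mathcal M_k(\tfrac12)&=2Z_a(\tfrac12)&&\text{if $a$ is odd and $W(\xi_a)=1$,}\\
\mathcal M_k'(\tfrac12)&=4Z_a(\tfrac12)\log k+O(1)&&\text{if $a$ is odd and $W(\xi_a)=-1$.}
\end{align*}
By \eqref{Z-factor}, each of these is positive and $\gg1$ for large $k$.

Put $\delta'=\delta/4$. Fix a non-zero smooth $w_0\ge0$ supported in $[0,1]$, and take $w(x)=w_0(K^{\delta'}(x-1))$. Then $\|w\|_{C^2}\ll K^{2\delta'}$ and $\sum_{k\equiv a \bmod m}w(k/K)\gg K^{1-\delta'}$. Let $j=0$ if $W(\xi_a)=1$, and $j=1$ otherwise. Theorem~\ref{thm-main}, with Cauchy's estimate when $j=1$, gives
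\[
\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)L^{(j)}(\tfrac12,\xi_k)
=\sum_{k\equiv a \bmod m}w\Big(\frac kK\Big)\mathcal M_k^{(j)}(\tfrac12)+O\big(K^{1-2\delta'}\log K\big).
\]
The right-hand side is non-zero for large $K$. Hence $L^{(j)}(\frac12,\xi_k)\neq0$ for some $k\equiv a \bmod m$ in $[K,K+K^{1-\delta'}]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-grh}]
We use the standard positivity argument, as in \cite{ILS,DDW}. Given $\varepsilon>0$, choose an even, real, smooth function $h$ compactly supported in $(-\frac14,\frac14)$, with $\int h=1$ and $\int h^2<2+\varepsilon$. Put $\phi=\widehat h^{\,2}$. Then $\phi\ge0$ on $\R$, $\phi(0)=\int\widehat\phi=1$, and $\widehat\phi(0)<2+\varepsilon$. Under GRH we have $\ord_{s=1/2}L(s,\xi_k)\le\cD(\phi,\xi_k)$. Theorem~\ref{thm-old} then gives
\[
\limsup_{K\to\infty}\frac mK\sum_{\substack{1\le k\le K\\k\equiv a \bmod m}}\ord_{s=\frac12}L(s,\xi_k)\le2-\frac{(-1)^a}2.
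\]
If $a$ is even, the bound is $\frac32$ and all orders are even. If $W(\xi_a)=-1$, the bound is $\frac52$ and all orders are odd. In both cases the order exceeds its minimal value by at most $\frac32$ on average, and a non-zero excess is at least $2$. So the members without minimal vanishing have upper density at most $\frac34$.
\end{proof}

\end{document}
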